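\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\Pr{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\Z{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\KK{{\mathbf K}}
\newcommand\eps{\varepsilon}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\Err{\operatorname{Err}}
\newcommand\diam{\operatorname{diam}}

\begin{document}
\title{Self-duality and Cardy's formula in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cardy's formula was recently proved for random Voronoi percolation and for independent bond percolation on the square lattice. We prove it for every monotone finite-range bond percolation model on $\Z^2$ that is carried to its dual by a translation, is invariant under a quarter turn, and has the box-crossing property. In particular, it holds for the dependent model that Bollob\'as and Riordan showed to have critical probability $1/2$, whatever the weights, and for a class of periodic models with independent edges. The proof uses neither exact solvability nor a small parameter.
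\end{abstract}

\section{Introduction}

Harris~\cite{Harris} and Kesten~\cite{Kesten} proved that bond percolation on $\Z^2$ is critical at its self-dual point. Bollob\'as and Riordan~\cite{BR} showed that the edges need not be independent: the same is true if the state of each edge is decided by a weighted majority of independent signs placed near it. Such models are expected to share much more, namely their whole large-scale behaviour at the critical point. Our aim is to prove this for crossing probabilities.

We start by describing the models. Let $v_x$, $x\in(\frac12\Z)^2$, be independent real random variables with a common symmetric distribution. Let $k$ be an odd integer, and put $b=(k/2,k/2)$. As usual, a dual edge is open when the edge it crosses is closed. A \emph{self-dual local model} is a rule declaring each edge of $\Z^2$ open or closed, with the following properties.
\begin{itemize}
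\item[(i)] The state of an edge is an increasing function of the variables within a bounded distance of its midpoint.
\item[(ii)] The rule commutes with translations in $k\Z^2$, and with the quarter turn about the origin.
\item[(iii)] An edge $e$ is open for $(v_x)$ if and only if the dual edge $e+b$ is open for $(-v_{x-b})$.
\item[(iv)] For each fixed aspect ratio, large rectangles are crossed the long way by an open path with probability bounded away from $0$.
\end{itemize}

A \emph{quad} $Q$ is a bounded Jordan domain with four boundary points $u_0,z,u_1,u_2$, in anticlockwise order. Write $\omega=e^{2\pi i/3}$. Let $F_Q$ map $Q$ conformally onto the triangle $\Delta$ with vertices $1,\omega,\omega^2$, sending $u_j$ to $\omega^j$. Cardy's prediction~\cite{Cardy}, in Carleson's form, is the number
\[
 \Phi(Q)=|F_Q(z)-1|/|\omega-1|.
\]
Let $H_\delta(Q)$ be the event that the open edges, scaled by $\delta$, contain a path in $\overline Q$ joining the arcs $u_0z$ and $u_1u_2$.

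\begin{theorem}\label{main}
In every self-dual local model, $\Pr(H_\delta(Q))\to\Phi(Q)$ as $\delta\to0$, for every quad $Q$.
\end{theorem}

Condition (iv) is automatic in the two cases of most interest. If $k=1$ and the rule also commutes with reflections, it follows from self-duality and the theorem of K\"ohler-Schindler and Tassion~\cite{KST}. This states that, for a positively associated measure with all the symmetries of $\Z^2$, a lower bound on crossings the short way gives a lower bound on crossings the long way. For independent edges and an axis of symmetry, (iv) follows from the classical Russo--Seymour--Welsh Theorem for periodic graphs~\cite[Chapter~6]{KestenBook}.

\begin{corollary}
Cardy's formula holds in each of the following models.

(a) The model of~\cite[Section~5.2]{BR} at its critical point. Here the $v_x$ are fair signs, and the edge with midpoint $m$ is open if $\sum_x w(x)v_{m+x}>0$. The weights $w\ge0$ are arbitrary, subject to having finite support, having the symmetries of the square, and excluding ties.

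(b) Independent bond percolation with probabilities $p_e\in(0,1)$ that are $k$-periodic, have the symmetries of the square, and satisfy $p_e+p_{e'}=1$ whenever the midpoints of $e$ and $e'$ differ by $b$.
\end{corollary}

For an example of (b), give probability $p$ to the edges meeting $3\Z^2$, probability $1-p$ to the edges of the faces centred on $3\Z^2+(\frac32,\frac32)$, and probability $1/2$ to the rest.

The universality of Cardy's formula was conjectured, and tested numerically, by Langlands, Pouliot and Saint-Aubin~\cite{LPS}. Smirnov~\cite{Smirnov} proved the formula for site percolation on the triangular lattice. It was extended to certain dependent models built from that lattice in~\cite{CNS,CL}, and Beffara~\cite{Beffara} analysed the obstacles to going further. In 2026 a preprint of OpenAI~\cite{OAI} established the formula for random Voronoi percolation. A companion preprint, quoted in~\cite[Section~1.2]{OAI}, treats independent bond percolation on $\Z^2$ with $p=1/2$. We do not use that result, which is the simplest case of Theorem~\ref{main}. Feng~\cite{Feng} has outlined a related approach to the high-temperature Ising model.

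The arguments of~\cite{Smirnov,OAI,Feng} switch colours. They rely on the fact that, given the geometry, the colours of the cells are fair coins. A bond model has no such symmetry, since vertices always belong to the open side and faces to the dual side.

Our proof owes its outline to~\cite{OAI}. From there we take four ideas: a Hilbert space indexed by loops and components of their complements; a cancellation among three strands; the observation that the resulting Bessel inequality makes sums around large loops small; and the use of surgery to exploit this. The description of Smirnov's observable by defects is due to Khristoforov and Smirnov~\cite{KS}. There are three new ingredients. We turn duality into a symmetry between the colours by means of lattice dislocations. We obtain the cancellation without any triangles or independent cells. Finally, we replace the transport along arcs in~\cite{OAI} by an argument on a cylinder.

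In Section~\ref{sec_prelim} we prove the arm estimates we need. Section~\ref{sec_sym} introduces the symmetric model, and Section~\ref{sec_orth} gives the orthogonality relation. Sums around loops are studied in Section~\ref{sec_loops}, and Theorem~\ref{main} is deduced in Section~\ref{sec_proof}.

\section{Preliminaries}\label{sec_prelim}

Throughout, $c$ and $C$ denote positive constants depending only on the model. We write $\kappa$ for a positive exponent that may be taken as small as we like, at the cost of the constants. The disc of radius $r$ about $z$ is $B(z,r)$, and $A(z;r,R)$ is the annulus with radii $r<R$.

An edge and its dual are the diagonals of a square, which we call a \emph{tile}. Rotate and scale so that the tiles are the unit squares of $\Z^2$. Colour the original vertices black and the dual vertices white. Exactly one diagonal of each tile is open. On each side of it draw an arc joining the midpoints of two sides of the tile. These arcs form disjoint curves, the \emph{strands}, which divide the plane into black and white clusters. The black clusters are the open clusters, thickened.

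Let $\xi_x$ be the pair of variables at the centre and at one fixed corner of the tile $x$, multiplied by $(-1)^{x_1+x_2}$. The $\xi_x$ are independent and identically distributed. By (i)--(iii), the arcs in a tile are a function of the nearby $\xi_y$, and this rule is invariant under all translations in $k\Z^2$. Such a translation is \emph{even} if it preserves the colours, and \emph{odd} if it exchanges them.

By (iv) and Harris' Lemma, any polygonal tube is crossed, and any annulus contains a circuit, of either colour, with probability bounded below at all large scales. Let $\mathcal A$ be such an event, say for black. By Harris' Lemma and Strassen's Theorem~\cite{Strassen}, we can couple the configuration with a second one that has the law conditioned on $\mathcal A$, is at least as black, and differs only within a bounded distance of the tube. We call this \emph{painting}. The painted configuration has density at most $1/\Pr(\mathcal A)$.

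Let $N(z;r,R)$ be the number of segments of strands crossing $A(z;r,R)$; this number is even. In this section all radii exceed a suitable constant. Circuits in disjoint annuli give the one-arm bound
\begin{equation}\label{one}
 \Pr(N(z;r,R)\ge2)\le C(r/R)^c.
\end{equation}

\begin{lemma}\label{tail}
For fixed $M$, the maximum number of disjoint segments of strands of diameter at least $r$ in a disc of radius $Mr$ has an exponential tail, uniformly in $r$.
\end{lemma}
\begin{proof}
Each segment crosses one of boundedly many rectangles, so consider the number $N$ of segments crossing one rectangle from left to right. Condition on the $j$th lowest of them, and on the variables that determine the tiles on or below it. The other variables are unconditioned. With probability at least $c$ they produce a black path from the top of the rectangle to within a bounded distance of this segment. At most $C$ strands pass through the remaining gap, so $\Pr(N>j+C\mid N\ge j)\le1-c$.
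\end{proof}

We call a random variable with bounded moments of all orders a \emph{count}. By H\"older's inequality, multiplying an indicator by a count changes a power bound on its expectation only by $\kappa$ in the exponent. We shall use this without comment.

For independent percolation, the next lemma is due to Kesten~\cite{Kesten87} and Garban~\cite[Appendix~B]{SS}. We adapt the proof of van den Berg and Nolin~\cite{vdBN}.

\begin{lemma}\label{four}
We have $\Pr(N(z;r,R)\ge4)\le C(r/R)^{1+c}$.
\end{lemma}
\begin{proof}
Let $Q=B(0,R)$. Let $Z$ and $Z_0$ be the numbers of black clusters meeting $\partial Q$ in the configurations restricted to $Q$ and to $A(0;R/2,R)$. Then $U=Z_0-Z$ is a count, and it is increasing in the variables in $B(0,R/3)$.

Partition the plane into squares of side about $10r$, all equivalent under even translations. For a square with centre $x\in B(0,R/4)$, let $X_x$ indicate a black circuit in $A(x;r,2r)$. Let $q_x$ be the probability that two black clusters of $Q$ join $B(x,r)$ to $\partial Q$. Painting the circuit merges two such clusters, so $\operatorname{Cov}(U,X_x)\ge cq_x$.

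Reveal all the other squares first. Then reveal the central squares one at a time, each only when it or a neighbour is known to meet a black cluster of $\partial Q$. This determines $U$. The event $V_x$ that the square at $x$ is revealed is independent of $X_x$, and has probability at most $C(r/R)^c$. The variables $1_{V_x}(X_x-\E X_x)$ are orthogonal. Hence, by Cauchy--Schwarz,
\[
 c\sum_xq_x\le \E\Big(U\sum_x1_{V_x}(X_x-\E X_x)\Big)\le C(R/r)^{1-c/2}.
\]
The same holds for white. If $N(x;r,2R)\ge4$, then two clusters of $Q$ of the same colour join $B(x,r)$ to $\partial Q$. Now average over the centres $x$.
\end{proof}

The next proof counts special points, in the manner of~\cite{BK,KSZ}.

\begin{lemma}\label{six}
We have $\Pr(N(z;r,R)\ge6)\le C(r/R)^{2+c}$. Also, the probability that $A(z;r,R)$ has three crossings of alternating colours, lying in a given half-plane with $z$ on its boundary, is at most $C(r/R)^{1+c}$.
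\end{lemma}
\begin{proof}
The second statement follows from the first, since two such events in opposite half-planes, with the colours reversed, give six strands.

Write $p_j(r,R)=\Pr(N(0;r,R)\ge j)$. We bound $p_j$ by downward induction on even $j\ge6$. For large $j$ the bound follows from Lemma~\ref{tail} and independence. Assume it for $j+2$.

Let $E(x,r)$ be the event that $N(x;r,R)\ge j$, that $N(x;4r,Mr)=j$, and that $N(y;\eps r,r/2)\le j$ for all $y\in B(x,(M+1)r)$. By the induction hypothesis we may fix $M$ large, and then $\eps$ small, so that
\begin{equation}\label{rec}
 p_j(r,R)\le\Pr(E(0,r))+\tfrac12(2M)^{-2}p_j(2Mr,R).
\end{equation}
Let $r_i=R(2M)^{-i}$ for $i\ge2$. We claim that $\sum_i(R/r_i)^2\Pr(E(0,r_i))\le C$.

Let $Q=B(0,R/2)$ and $x\in B(0,R/4)$. On $E(x,r)$, paint a black circuit in $A(x;2r,3r)$. The $j/2$ white sectors between the strands now lie in distinct white clusters of $Q$, each meeting $\partial Q$. Call a connected subset of the interior of $Q$ a \emph{hub} if it touches all these clusters and enters none. The black cluster of the circuit within $B(x,Mr)$ is a hub. Any two hubs meet, since otherwise they and the exterior of $Q$ would form a plane $K_{3,3}$ with three of the clusters.

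Suppose that some hub has diameter less than $\eps r$. It lies in $B(x,(M+1)r)$ and avoids $B(x,3r/2)$. Together with the clusters it divides $Q$ into regions, each containing the ends on $\partial Q$ of at most two of the $j$ original strands. These strands start in $B(x,r)$ and do not enter the clusters, so $j-2$ of them pass through the hub. As $2(j-2)>j$, this contradicts $E(x,r)$.

Thus the family of clusters determines $r$ up to a bounded factor, and determines $x$ to within $O(r)$. The number of such families is a count. Summing over $i$, and over $x$ in a grid of spacing about $r_i$, proves the claim.

By \eqref{rec}, $\sum_i(R/r_i)^2p_j(r_i,R)\le C$. So some bounded $i$ has $p_j(r_i,R)\le\frac12(r_i/2R)^2$. Repeat with $r_i/2$ in place of $R$. The annuli are independent, and each step gains a factor $1/2$ over the quadratic bound while changing the radius by a bounded factor.
\end{proof}

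\section{Making the colours symmetric}\label{sec_sym}

\subsection{Dislocations}

For $\beta\in k\Z^2$, let $\Pi_\beta$ be obtained by cutting the plane along the positive $x$-axis, and regluing after translating the upper side by $\beta$. In other words, we slide by $\beta_1$ and insert or delete $|\beta_2|$ rows. We discard the tiles within a bounded distance of the origin. Near every other tile the surface is isomorphic to the plane, so independent variables $\xi_x$ define strands on it. The cut is invisible: in a disc avoiding the origin we see the original model. If $\beta$ is even, the colours are defined globally.

\begin{lemma}\label{disloc}
For each fixed even $\beta$, Lemma~\ref{four} holds for the annuli about the origin in $\Pi_\beta$.
\end{lemma}
\begin{proof}
Fix a large $M$, and let $J=\lceil\log^3M\rceil$. By independence, it suffices to show that four strands cross $A(0;r,Mr)$ with probability at most $CJ^3M^{-1-c}+o(1)$ as $r\to\infty$.

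Pass to the universal cover of the annulus, and \emph{develop} it into the plane by translating sheet $j$ through $j\beta$. Both this map and the projection to $\Pi_\beta$ are local isomorphisms. Take four consecutive lifted crossings, the first starting on sheet $0$. Each passage through a sheet crosses the left half-plane. So, by Lemma~\ref{tail} at each of $O(\log M)$ scales, with probability at least $1-M^{-2}$ all four stay in the sheets $|j|\le J$.

Choose segments of the first three whose developed images cross $A(0;2r,Mr/2)$. Let $U$ be the set of lifted tiles on whose variables these segments depend. Suppose that one of the two maps is not injective on $U$. Then $U$ comes within $O(J)$ of a non-trivial deck translate of itself, and a lift of the fourth crossing lies in between. So six strands run from a disc of radius $O(J)$ to distance $r/2$. By Lemma~\ref{six}, this has probability $o(1)$.

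If both maps are injective, then three given curves are as likely to be strands in $\Pi_\beta$ as their images are in the plane. A triple of plane curves is the image of at most $(2J+1)^3$ triples. So the remaining probability is at most $(2J+1)^3\E(N^3;N\ge3)$, where $N=N(0;2r,Mr/2)$ in the plane. As $N$ is even, Lemmas~\ref{tail} and~\ref{four} complete the proof.
\end{proof}

\subsection{The block model}

Let $w$ be a large multiple of $2k$, and divide the plane into \emph{cells} of $w$ by $w$ tiles. From now on we rescale, so that tiles have side $\delta$ and cells have side $a=w\delta$, with $1/a$ an integer.

A \emph{board} is either a cylinder $(\RR/n\Z)\times\RR$, with $n$ an integer, or a \emph{polygon}. The latter is a closed Jordan domain $D$ made of unit squares, with three lattice points $u_0,u_1,u_2$ marked anticlockwise on its boundary. Let $\Gamma$ be the graph formed by the sides of the cells in the board. For a polygon we add a vertex $\infty$, joined to the $u_j$ by three edges outside $D$, so there are three outer faces. Give each face $f$ an independent fair bit $s_f$. The \emph{data} of a face are its bit and any variables $\xi_x$ in it.

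A \emph{cut} is a finite set $\sigma$ of edges of $\Gamma$, and its \emph{ends} are its vertices of odd degree. For an edge $e$ between faces $f$ and $f'$, set
\[
 t_e=s_f+s_{f'}+1_{\{e\in\sigma\}}\pmod2.
\]
We define a configuration $Y^\sigma$ of strands as follows.
\begin{itemize}
\item Two cells are glued along $e$ as usual if $t_e=0$. If $t_e=1$, we first slide one of them $k$ tiles along $e$, in a fixed direction. The arcs are then given by the rule of the model.
\item Along an edge $e$ of $\partial D$ we discard a bounded layer of tiles. We join the loose ends in consecutive pairs, in one of the two possible ways according to $t_e$. An edge $e$ at $\infty$ carries a strand if $t_e=1$.
\item Around each vertex we erase a bounded square of tiles. We join the loose ends by a fixed non-crossing rule, leaving one over if their number is odd.
\end{itemize}
Write $Y=Y^\emptyset$. Reverse the colours in the cells with $s_f=1$, and colour the outer faces by their bits. Then the strands of $Y$ separate black from white; this fixes the convention along $\partial D$. Given the bits, the black set is increasing in suitably signed variables, so we may still paint. Reversing all the bits exchanges the colours and preserves the strands.

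In $Y^\sigma$ the colours are reversed across $\sigma$, and a strand terminates at each end of $\sigma$. Every cycle of $\Gamma$ bounds a set of faces, whose bits we may reverse. Hence \emph{the law of $Y^\sigma$ depends only on the ends of $\sigma$}. For the same reason, in a disc containing no end, $Y^\sigma$ has the law of $Y$.

The following lemma plays the part of the gluing theorem of Schramm and Smirnov~\cite{SS}.

\begin{lemma}\label{couple}
Fix a finite rectangle of cells and their bits, and let $w\to\infty$. We can couple $Y$ with the original model so that the following holds with probability tending to $1$. Away from the boundary of the rectangle, every black path, white path or segment of a strand in either configuration is uniformly within distance $a$ of one in the other. Disjoint segments of strands correspond to disjoint segments.
\end{lemma}
\begin{proof}
Measure lengths in tiles. Two cells can be glued across $e$ using any bounded vector $\beta_e\in k\Z^2$, as in $\Pi_\beta$. In $Y$ the parity of $\beta_e$ is $t_e$. The vectors $\beta'_e=(s_{f'}-s_f)(k,0)$ have the same parities. Apart from the holes at the vertices, they give the ordinary plane, with some cells displaced by $(k,0)$.

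We pass from $\beta$ to $\beta'$ one edge at a time. Move a point $x$ along $e$, using $\beta'_e$ behind $x$ and $\beta_e$ ahead of it. At every stage, the surface about $x$ and about each vertex is an even dislocation. Fix $\eta\ll\eta'\ll1$. We move $x$ in bounded steps, except that it jumps over the parts of $e$ within $\eta w$ of its ends. Finally, we fill in the holes. All these surfaces can be built from one supply of variables, so that a step alters only a disc of bounded radius, and a jump or a filling alters only a disc of radius $2\eta w$.

Let $S$ be the $\eta'w$-neighbourhood of the edges. Consider which points of $\partial S$ are joined within $S$ by black paths, white paths or strands. A step cannot change this unless four strands run from the altered disc to distance $\eta w/2$. For a jump or a filling, the distance is $\eta'w$. By Lemma~\ref{disloc}, the total probability of a change is
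\[
 O\big(w(\eta w)^{-1-c}\big)+O\big((\eta/\eta')^{1+c}\big).
\]
If $\eta'$ is small, then by (iv) it is unlikely that $S$ contains a monochromatic path of diameter $w/4$, in either the first or the last configuration. The result follows.
\end{proof}

From now on, $o(1)$ denotes a quantity tending to $0$ as first $\delta\to0$ and then $a\to0$, all other lengths being fixed. By Lemma~\ref{couple}, the crossing estimates hold for $Y$ given the bits, at all scales above $10a$. So do \eqref{one} and Lemmas~\ref{four} and~\ref{six}, up to errors vanishing with $\delta$. The proof of Lemma~\ref{tail} applies to $Y$ directly. On a cylinder, the probability that a strand crosses a band of height $hn$ decays exponentially in $h$.

\subsection{Switching}

A curve is \emph{clear} of a set if their distance exceeds $10a$. In a polygon, curves may also run along the three edges at $\infty$. These edges count as clear of a strand unless it passes through $\infty$.

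Let $\ga_1,\ga_2$ be disjoint curves joining two disjoint discs, and let $W$ be one of the two regions between them. We allow the second disc to be the outside of a circle concentric with the first. A \emph{seam} is a curve in $W$ that joins the discs and is clear of $\ga_1\cup\ga_2$. Extending a seam radially to the centres, and approximating it by a path in $\Gamma$, gives a cut $\sigma$.

Call the faces within distance $a$ of $\ga_1\cup\ga_2$ \emph{frozen}. Whether $\ga_1$ and $\ga_2$ are segments of strands depends only on the frozen data, and the answer is the same for $Y$ and for $Y^\sigma$. The law of $Y^\sigma$ does not depend on the seam. So, by summing over the possible curves, we can convert a sum over pairs of strands of $Y$ with a seam into a sum over pairs of strands of $Y^\sigma$ with a seam, and conversely. The same applies to more than two curves, given a seam clear of them all. We call this \emph{switching}.

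\begin{lemma}\label{seam}
Fix the two discs. With probability $1-o(1)$, whenever three segments of strands of $Y^\sigma$ join them, the region between any two that contains the third has a seam.
\end{lemma}
\begin{proof}
If there is no seam, then the region has a crosscut of diameter $O(a)$ from one strand to the other. In a polygon, there may instead be a chain of such crosscuts and outer faces. The third strand must pass through one of the short crosscuts.

Fix a small $\eta$. If this crosscut is at least $\eta$ from the discs and from the boundary of the board, then six strands run from a disc of radius $O(a)$ to distance $\eta/2$. This has probability $o(1)$ by Lemma~\ref{six}.

If it is within $\eta$ of a disc, then three strands, and so four, run from a disc of radius $2\eta$ to a fixed distance. By Lemma~\ref{four} this has probability $O(\eta^c)$.

If it is within $\eta$ of $\partial D$, then one strand is separated from $\partial D$ by another, which gives three alternating crossings in a half-plane. This has probability $O(\eta^c)$ by Lemma~\ref{six}, using the one-arm bound near the corners and marked points. Now let $\eta\to0$.
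\end{proof}

\begin{lemma}\label{five}
Suppose that $z$ is the only end of $\sigma$ in the disc $B(z,2R)$. At least three strands of $Y^\sigma$ cross $A(z;r,R)$ with probability at most $C(r/R)^c+o(1)$. At least five do so with probability at most $C(r/R)^{2-\kappa}+o(1)$.
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{seam}, switching and \eqref{one}.

Let $\pi(M)$ be the upper limit of the second probability when $R/r=M$. By scaling, it does not depend on $r$. Since $\pi(2MM')\le\pi(M)\pi(M')$, the exponent $\tau=\lim(-\log\pi(M)/\log M)$ exists. Suppose that $\tau<2$. Take $r=1$ and $h=M^\eps$, where $2-2\eps>\tau$. In the exponents below, $o(1)$ refers to $M\to\infty$.

Take five consecutive crossings, and let $\ga,\ga'$ be the neighbours of the middle one. Suppose first that $\ga$ and $\ga'$ come within distance $10$ of each other at a radius between $s$ and $2s$, where $h\le s\le M/4$. Then six strands run from a disc of radius $10$ there to distance $s/8$. Also, five strands cross each of $A(z;1,s/2)$ and $A(z;4s,M)$. By Lemma~\ref{six}, summing over dyadic $s$, this has probability at most
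\[
 \sum_sCs^{-c}\pi(s/2)\pi(M/4s)\le M^{-\tau-c\eps+o(1)}.
\]

Otherwise, switch along a seam between $\ga$ and $\ga'$, to obtain four strands of $Y$. Suppose that six strands of $Y$ cross $A(z;4,h/2)$. Switching back in $A(z;h,M)$ bounds the probability of this case by $h^{-2-c}(M/h)^{-\tau+o(1)}$, which is again at most $M^{-\tau-c\eps+o(1)}$.

In the remaining case, say that the facing sides of $\ga$ and $\ga'$ are white, and paint a white circuit in $A(z;2,3)$. Let $Q=B(0,M/8)$, and let $z\in B(0,M/16)$. Now $\ga$ and $\ga'$ lie on different strands of $Q$. Each of these makes a single visit from outside $B(z,h/2)$ to $B(z,4)$. In one direction along the channel between them, they never again come within distance $10$ of each other outside $B(z,h)$.

For given strands and a given direction, any two centres $z$ with this property are within distance $2h$. Otherwise, the one further along the channel would contradict the property for the other. Averaging over $z\in\Z^2\cap B(0,M/16)$ and using Lemma~\ref{tail}, this case has probability at most $(h/M)^{2-\kappa}$. All three bounds are smaller than $M^{-\tau}$ by a power of $M$, which is a contradiction.
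\end{proof}

\section{An orthogonality relation}\label{sec_orth}

We shall attach vectors in $\CC^2$ to the points near a loop. They will be nearly orthogonal, and their expectations will give the gradient of Smirnov's observable.

\subsection{Wedges and labels}

Let $z\in\Z^2$. Let $r\ge2$ and $\rho\ge100r$ be powers of two, with $B(z,2\rho)$ a disc in the board. A \emph{wedge} of radius $\rho$ at $z$ consists of two segments $\ga_1,\ga_2$ of strands of $Y$ crossing $A(z;r,\rho)$, and a region $W$ between them. We require that $W$ has a seam, and that the two strands have the same colour on the sides facing $W$. We describe the case where this colour is white.

The wedge is \emph{shut} if no black path in $W$ joins the circles of radii $r$ and $2r$. Let $\alpha$ be the conditional probability of this event, given the frozen data.

Let $\sigma$ be the cut given by a seam, chosen by some fixed rule. In $Y^\sigma$ an odd number of further strands cross the annulus in $W$. Suppose that exactly three strands cross the annulus in all. Number them $0,1,2$ anticlockwise, with $0$ the one in $W$. The strand starting at $z$ first reaches radius $\rho$ along one of them, say number $J$. For $e\in\{1,i\}$, move the end of the cut to $z+re/2$ by adding a straight segment, and let $J_e$ be the corresponding number. Put
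\[
 \varphi=(\omega^{J_1}-\omega^J,\ \omega^{J_i}-\omega^J)\in\CC^2.
\]
If more than three strands cross, put $\varphi=0$. The \emph{weight} of the wedge is
\[
 \psi=\frac{\E(\varphi\mid\text{frozen data})}{\max(\alpha,c_0)}.
\]
Here $c_0>0$ is chosen so that $A(z;1.2r,1.8r)$ contains a white circuit with probability at least $2c_0$.

Next we measure how far the weight is from being local. Let $s$ be a power of two with $8r\le s\le\rho/4$. The wedge is \emph{free at $s$} unless some seam is clear of two further crossings of $A(z;2s,\rho)$ by strands of $Y$, disjoint from $\ga_1\cup\ga_2$. Let $s$ be the largest value at which the wedge is free. The \emph{error} of the wedge is the conditional probability, given the frozen data, that five strands of $Y^\sigma$ cross $A(z;4r,s)$. If there is no such $s$, the error is $1$. A wedge is \emph{tame} if its error is less than $1$. Let $\Err_z$ be the sum of the errors of all wedges of radius $\rho$ at $z$.

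We shall use two observations repeatedly. First, each $\ga_i$ is connected and lies outside the region enclosed by any two seams. So, inside $B(z,\rho/2)$, the cuts from two seams differ by the boundary of a set of cells that are not frozen. Hence, given the frozen data, the law of $Y^\sigma$ in $B(z,\rho/3)$ does not depend on the seam.

Second, suppose that $\ga_1,\ga_2$ prolong to longer segments that still have a seam, crossing a larger annulus or reaching another disc. Extra crossings come in pairs, so by freeness the added parts avoid $B(z,2s)$. Freezing them therefore changes neither $\alpha$ nor the conditional law of $Y^\sigma$ in $B(z,s)$. If only three strands cross $A(z;4r,s)$, then $\varphi$ is determined within $B(z,s)$. Consequently,
\begin{equation}\label{prolong}
 \text{prolonging a wedge changes its weight by at most $C$ times its error.}
\end{equation}

A \emph{label} is a pair $\la=(L,C)$, where $L$ is a closed strand of $Y$ and $C$ is a component of the set of points clear of $L$. Its \emph{size} is $\min(\diam L,\diam C)$. A shut tame wedge \emph{belongs} to $(L,C)$ if $\ga_1\subset L$, and the wedge has a seam that ends in $C$ and is clear of $L$ outside $B(z,3r)$.

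\begin{lemma}\label{tame}
Consider a shut tame wedge, with $s$ as above.

(a) The only strands crossing $A(z;r,\rho)$ are $\ga_1$ and $\ga_2$, so they lie on one loop $L$.

(b) If the wedge belongs to $(L,C)$, then $L$ has no further crossing of $A(z;2s,\rho)$. Every crossing of $A(z;4r,\rho)$ that lies in $W$ and is clear of $L$ lies in $C$. In particular, the label is unique.

(c) The set $C$ is on the white side of $L$. In the definition of belonging, $L$ may be replaced by the black cluster that it bounds.
\end{lemma}
\begin{proof}
No strand crosses in $W$, as the wedge is shut. Crossings outside $W$ come in pairs, and every seam is clear of them, so freeness excludes them. This proves (a). The first part of (b) also follows from parity and freeness.

Hence, within $W$, the circle of radius $3s/2$ meets $L$ only in $\ga_1\cup\ga_2$. As the error is less than $1$, each $\ga_i$ crosses $A(z;4r,s)$ just once. Two disjoint clear crossings in $W$ therefore enclose a region whose points at radius $3s/2$ are all clear. So they are joined by a clear arc of this circle.

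Finally, outside $B(z,3r)$ the seam is beyond the arcs of $L$ in $W$ that start on the inner circle, and it never meets the arcs that start on the outer circle. So there it lies on the white side of $L$, where being clear of $L$ is the same as being clear of the cluster.
\end{proof}

Let $\Psi^\rho_z(\la)$ be the total weight of the shut tame wedges of radius $\rho$ at $z$ that belong to $\la$. By (a) there are at most two shut tame wedges, so $\sum_\la|\Psi_z^\rho(\la)|\le C$.

Fix a maximum radius $\rho_*$. On a cylinder we take $\rho_*=n/10$. In a polygon we consider only points $z$ at distance at least $10\rho_*$ from the boundary. Let $\rho(\la)$ be the largest power of two not exceeding a tenth of the smaller of $\rho_*$ and the size of $\la$. Put
\[
 \Psi_z(\la)=\Psi_z^{\rho(\la)}(\la),
\]
with $\Psi_z(\la)=0$ if $\rho(\la)<100r$. By \eqref{one}, $\sum_\la|\Psi_z(\la)|$ is a count.

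\begin{lemma}\label{err}
We have $\E\Err_z\le C(r/\rho)^{2-\kappa}+o(1)$. Moreover, the sum of $|\Psi_z(\la)-\Psi_z^\rho(\la)|$ over the labels with $\rho(\la)\ge\rho$ is at most a count times $\Err_z$.
\end{lemma}
\begin{proof}
Consider the wedges whose largest free value is a given $s<\rho/4$. Each has a seam clear of two further crossings of $A(z;4s,\rho)$. Freezing these as well does not affect $B(z,2s)$. Switch along this seam. The four crossings survive, so by parity five strands of $Y^\sigma$ cross $A(z;4s,\rho)$.

The expected total error of these wedges is therefore at most the expectation of a count, on the event that five strands cross both $A(z;4r,s)$ and $A(z;4s,\rho)$. By Lemma~\ref{five} this is at most $C(r/\rho)^{2-\kappa}+o(1)$. When $s=\rho/4$, or when there is no free value, just one of the two annuli is needed. Sum over $s$.

For the second statement we may assume that $\Err_z<1$, so all wedges of radius $\rho$ are tame. Let $\rho(\la)=\rho'>\rho$. A wedge of radius $\rho'$ belonging to $\la$ restricts to one of radius $\rho$, which belongs to $\la$ by Lemma~\ref{tame}(b).

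Conversely, take a wedge of radius $\rho$ belonging to $\la$. Both $L$ and $C$ leave $B(z,\rho')$, so we can prolong the strands along $L$ and the seam within $C$. By Lemma~\ref{tame}, the seam cannot cross $A(z;r,\rho)$ outside $W$. We obtain a wedge of radius $\rho'$ that is free at $s$, hence tame, and belongs to $\la$. Now apply \eqref{prolong}.
\end{proof}

\subsection{Two points}

Let $z$ and $u$ be at distance $d\ge10^6r$. We allow the inner radii at $z$ and $u$ to differ by a factor of two. Let $\sigma$ have ends $z$ and $u$. If exactly three strands of $Y^\sigma$ join the two inner discs, call them $\ga_0,\ga_1,\ga_2$, anticlockwise around $z$. Define $\varphi_{z,j}$ and $\varphi_{u,j}$ like $\varphi$, at each point numbering these strands anticlockwise from $\ga_j$. Otherwise let both be $0$. For a vector $x\in\CC^2$, write $x^*$ for its conjugate transpose.

\begin{lemma}\label{two}
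Let $\rho$ be the largest power of two below $\min(d,\rho_*)/100$, and suppose that $\rho\ge200r$. Let $G$ be either $1$, or the indicator that a curve leaves a given region containing $B(z,2\rho)\cup B(u,2\rho)$. Then, up to an error $O((r/\rho)^{2+c})+o(1)$,
\begin{equation}\label{twopt}
 \E\sum_\la G(L)\,\Psi_z(\la)\Psi_u(\la)^*
 =\E\sum_{j\in\Z_3}G(\ga_{j+1}\cup\ga_{j+2})\,\varphi_{z,j}\varphi_{u,j}^*.
\end{equation}
If $G=1$, the right-hand side is zero.
\end{lemma}
\begin{proof}
We call a term \emph{negligible} if it is bounded by a count times $\Err_z$ times the indicator that a strand crosses $A(u;r,\rho)$, or by the same with $z$ and $u$ exchanged. The last two factors are independent. So, by Lemma~\ref{err} and \eqref{one}, negligible terms have expectation $O((r/\rho)^{2+c})+o(1)$.

Only labels of size at least $d/2$ contribute. By Lemma~\ref{err} we may replace $\Psi$ by $\Psi^\rho$, and we may disregard wedges that are not tame.

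A \emph{corridor} consists of two segments of strands of $Y$ joining the inner discs, and a region between them that has a seam and is faced by the same colour on both. Its initial parts form wedges at $z$ and $u$. We claim that two shut tame wedges, at $z$ and at $u$, belong to a common label if and only if they come from a corridor.

Suppose that both belong to $(L,C)$. By Lemma~\ref{tame}, $L$ consists of two segments joining the discs, which prolong both wedges, and two pieces inside $B(z,\rho)$ and $B(u,\rho)$. Follow the seam at $z$, then a path in $C$, then the seam at $u$. This curve is clear of the two segments. It cannot cross either annulus outside the wedge, since there the black sides of the two crossings face each other, while $C$ is on the white side of $L$. So it contains a seam, and we have a corridor.

Conversely, take a corridor whose wedges are shut and tame. Its seam is clear of $L$ outside $B(z,3r)\cup B(u,3r)$. A part of the seam running from one of these discs to the other lies in a single component. Both wedges belong to this component by Lemma~\ref{tame}(b). This proves the claim, and shows that $G(L)$ is determined by the two segments.

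Now freeze the faces near the whole corridor. The configurations near $z$ and near $u$ are then conditionally independent. As in \eqref{prolong}, up to negligible terms the left-hand side of \eqref{twopt} is
\[
 \E\sum_{\text{corridors}}G\,
 \frac{\alpha_z}{\max(\alpha_z,c_0)}\,\frac{\alpha_u}{\max(\alpha_u,c_0)}\,
 \E(\varphi_z\varphi_u^*\mid\text{frozen data}).
\]
Here $\varphi_z$ and $\varphi_u$ are defined from the three strands of $Y^\sigma$ joining the discs, and the factors $\alpha_z,\alpha_u$ come from the condition that the wedges are shut. We show below that the expected number of corridors with $\alpha_z<c_0$ is $o(1)$. Granting this, we delete the two fractions and switch. By Lemma~\ref{seam}, with probability $1-o(1)$ each of the three pairs among $\ga_0,\ga_1,\ga_2$ is counted. This gives \eqref{twopt}.

To bound $\alpha_z$, let $Y'$ be obtained by resampling the frozen data. Then $Y'$ is independent of these data, and it agrees with $Y$ at distance more than $5a$ from the two segments. With conditional probability at least $2c_0$, it contains a white circuit in $A(z;1.2r,1.8r)$. Suppose that it does, but that $Y$ has a black path $P$ in the corridor from radius $r$ to radius $2r$.

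Choose points around the circuit, each within $5a$ of the segments, so that consecutive points are either within distance $a$ or joined by an arc that is white in $Y$. Link each point to the nearest point of the segments. Two consecutive links and the arc between them form a \emph{bridge}. The circuit has intersection number $\pm1$ with $P$, so some bridge has non-zero intersection number with $P$.

Fix a small $\eta$. If this bridge has diameter at least $\eta$, then $P$ separates a long white arc from a nearby segment. So six alternating paths run from a disc of radius $O(a)$ to distance $\eta/4$. If its diameter is less than $\eta$, then two distinct passages of the segments, and a strand separating one of them from $P$, run through a disc of radius $2\eta$ to distance $r/10$. By Lemma~\ref{six}, these events have probability $o(1)+O(\eta^c)$. So the expected number of corridors with $\alpha_z<c_0$ is indeed $o(1)$.

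Finally, the three strands have opposite cyclic orders at $z$ and at $u$. Thus $\varphi_{z,j}=\omega^{-j}\varphi_{z,0}$, while $\varphi_{u,j}=\omega^j\varphi_{u,0}$. As $\sum_j\omega^{-2j}=0$, the right-hand side of \eqref{twopt} vanishes when $G=1$.
\end{proof}

Unless stated otherwise, we now take $r=2$. Lemma~\ref{two} gives
\begin{equation}\label{kernel}
 \Big|\E\sum_\la\Psi_z(\la)\Psi_u(\la)^*\Big|\le C\min(1+|z-u|,\rho_*)^{-2-c}+o(1).
\end{equation}

In a polygon, let $z$ be a vertex of $\Gamma$ in $D$, and let $\sigma$ have ends $z$ and $\infty$. With probability $1/4$ all three edges at $\infty$ carry strands. In that case the strand from $z$ ends along one of these edges, say the one at $u_J$. Following~\cite{KS}, put
\[
 F(z)=\E\big(\omega^J\mid\text{all three edges at $\infty$ carry strands}\big).
\]
Let $\la_*$ be the label of $Y$ whose loop passes through $\infty$ along the edges at $u_1$ and $u_2$, and whose component contains $u_0$. If there is no such label, we put $\Psi_z(\la_*)=0$.

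\begin{lemma}\label{onept}
We have
\[
 \big(F(z+1)-F(z),\,F(z+i)-F(z)\big)=4\E\Psi_z(\la_*)+O(\rho_*^{-2+\kappa})+o(1).
\]
\end{lemma}
\begin{proof}
Moving the end of the cut within $B(z,r)$ changes $J$ only if all three strands from $\infty$ reach this disc. So the left-hand side is $4\E\varphi$, where $\varphi$ is defined from these three strands, numbered by the marked points. Argue as in Lemma~\ref{two}, with $\infty$ in place of the disc at $u$. We use only the corridor bounded by the strands from $u_1$ and $u_2$, with its seam ending at $u_0$. The errors are bounded by a count times $\Err_z$, with $\rho$ of order $\rho_*$.
\end{proof}

\section{Sums around loops}\label{sec_loops}

In this section the board is a cylinder whose circumference $n$ is a power of two. Let
\[
 T(\la)=\sum_z\Psi_z(\la).
\]
For a function $f$ of labels, put $\|f\|^2=n^{-2}\E\sum|f(\la)|^2$. The sum is over the labels with $\diam L>n/10$ whose loop has its lowest point at a height in $[0,n)$. For $v,x\in\CC^2$, write $v\cdot x=v_1x_1+v_2x_2$. Our aim is the following lemma.

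\begin{lemma}\label{rank}
For every $\theta>0$ there is an $n_1$ with the following property. If $a$ and then $\delta$ are small enough, there are a power of two $n\in[1/\theta,n_1]$ and a unit vector $v\in\CC^2$ such that $\|v\cdot T\|\le\theta$ on the cylinder of circumference $n$.
\end{lemma}

We need two preparations. The first shows that $T$ is close to a bounded function. Write $\Psi_{z,r}$ for $\Psi_z$ defined with inner radius $r$, and let $T_r=(2/r)\sum_z\Psi_{z,r}$. Thus $T_2=T$.

\begin{lemma}\label{coarse}
If $r\le n/10^8$, then $\|T-T_r\|\le C(r/n)^c+o(1)$.
\end{lemma}
\begin{proof}
It suffices to bound $\|T_{2r}-T_r\|$. Consider the coordinate corresponding to $e\in\{1,i\}$. Then $T_{2r}-T_r=r^{-1}\sum_z\Delta_z$, where
\[
 \Delta_z=\Psi_{z,2r}-\Psi_{z,r}-\Psi_{z+re/2,r}.
\]
Partition the cylinder into squares $Q$ of side about $n/100$. Let $G$ indicate that a curve leaves the concentric square $3Q$. We estimate $\E\sum_\la G(L)\Delta_z\overline{\Delta_u}$ for $z,u\in Q$.

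By \eqref{one}, it is always at most $C(r/n)^c$. For $|z-u|\gg r$, apply Lemma~\ref{two} to each of the three terms at $z$, against a fixed term at $u$. The three terms record moves of the end of the cut from $z$ to $z+re$, from $z$ to $z+re/2$, and from $z+re/2$ to $z+re$. If only three strands cross $A(z;2r,\rho)$, then the right-hand sides of \eqref{twopt} cancel for each $j$. By Lemma~\ref{five}, the expectation is therefore $O((r/|z-u|)^{2+c})+o(1)$. Summing the smaller of the two bounds,
\[
 \E\sum_\la G(L)\Big|r^{-1}\sum_{z\in Q}\Delta_z(\la)\Big|^2\le Cn^2(r/n)^c+o(1).
\]

A loop of diameter greater than $n/10$ leaves $3Q$ whenever it contributes to $Q$. If its height is at most $hn$, it contributes to at most $Ch$ squares, and we apply Cauchy--Schwarz. Take $h=\log^2(n/r)$. Taller loops have probability at most $e^{-ch}$, and for them the trivial bound on $\Psi$ suffices.
\end{proof}

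The second preparation concerns loops that are small compared with the board. If $\diam L\le\rho_*$, then $T(\la)$ is determined near $L$, and does not depend on the board. For a power of two $m$, let
\[
 c(m)=m^{-2}\E\sum|T(\la)|^2,
\]
where the sum is over the labels with $m\le\diam L<2m$ and $L\cap B(0,m)\ne\emptyset$.

\begin{lemma}\label{closed}
For every $m_0$ we have $\sum_{m\le m_0}c(m)\le C+o(1)$, with $C$ independent of $m_0$.
\end{lemma}
\begin{proof}
Take a cylinder of circumference about $100m_0$, and a square $Q$ of side $10m_0$. By \eqref{kernel},
\[
 \E\sum_\la\Big|\sum_{z\in Q}\Psi_z(\la)\Big|^2\le Cm_0^2+o(1).
\]
By translation invariance, the labels with $m\le\diam L<2m$ whose loops lie well inside $Q$ contribute at least a constant times $m_0^2c(m)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rank}]
By Lemma~\ref{coarse}, we may fix a small $\eta_0$ so that $\|T-T_r\|\le\theta/10$ when $r=\eta_0n$. The function $T_r$ vanishes on labels of size less than $r$. With bounds depending on $\eta_0$, the quantity $n^{-2}\sum|T_r(\la)|^2$, summed as in the norm, is a count. So is the number of labels of size at least $\eta_0n$. Indeed, if several components for one loop cross an annulus, then between consecutive ones the loop contains a long segment, and Lemma~\ref{tail} applies.

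It therefore suffices to prove the following for each $\eps>0$, and then to choose $v$ with $v\cdot X=0$.

\begin{quote}
$(*)$ We can choose $n$ and a deterministic $X\in\CC^2$ so that, with probability at least $1-C\eps$, every label of size at least $\eta_0n$ whose loop meets the band $0\le y\le n$ has $T(\la)$ within $C\eps n$ of $0$, $X$ or $-X$.
\end{quote}

Let $T^\rho=\sum_z\Psi_z^\rho$, with $\rho$ of order $n^{3/4}$. By Lemma~\ref{err}, replacing $T$ by $T^\rho$ changes the values on these labels by a total that is $O(n^{2/3})$ in expectation. So we work with $T^\rho$. In the geometric description below, lengths are measured in units of $n$.

\medskip\noindent\emph{The setting.}
Choose $H$ so that the following holds with probability at least $1-\eps$. All clusters meeting the band lie in $|y|<H/4$, and there are black clusters $K_+$ and $K_-$ that wind round the cylinder and lie in $H/2<\pm y<H$. We can select these by looking only at the upper and the lower half of the cylinder, respectively.

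Let $X_+$ be the value of $T^\rho$ on the label formed by the lower boundary of $K_+$ and the component containing the lower end of the cylinder. Define $X_-$ symmetrically. Then $X_+$ and $X_-$ are independent.

Let $\ell_1$ and $\ell_2$ be the vertical lines $x=0$ and $x=1/2$. If $\eta$ is small, then two further statements hold with probability at least $1-\eps$.
\begin{itemize}
\item[(a)] Each cluster of diameter at least $\eta_0$ meeting the band either crosses or avoids the $\eta$-neighbourhood of each line.
\item[(b)] No disc of radius $3\eta$, centred on one of the lines at height $|y|\le H+1$, has four strands running to distance $1/20$.
\end{itemize}
The first follows from translation invariance and Lemma~\ref{tail}, and the second from Lemma~\ref{four}.

Call a label \emph{planar} if its loop stays at distance $\eta/20$ from one of the lines. In that case we may cut the cylinder along the line and copy its data into a much larger cylinder, with fresh data elsewhere. This gives a label there with the same value of $T^\rho$.

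Let $\la=(L,C)$ be a label as in $(*)$. Let $K$ be the cluster bounded by $L$ on the side away from $C$. By the symmetry between the colours, we may assume that $K$ is black. By (a), either $\la$ is planar, or $K$ crosses the neighbourhoods of both lines. Assume the latter.

Put $\KK=K\cup K_+\cup K_-$. Let $G$ be the set of points of $C$ that lie between $K_-$ and $K_+$ and are clear of them. This is a bounded component of the set of points clear of $\KK$. We also allow $K$ to be absent, taking $C$ to be the whole cylinder.

\medskip\noindent\emph{The surgery.}
Let $x_i$ be the abscissa of $\ell_i$. The \emph{operation at $\ell_i$} has two parts. First, paint a black vertical crossing in each of the two rectangles
\[
 \eta/10\le|x-x_i|\le\eta/5,\qquad |y|\le H.
\]
Second, cover the boundary of the rectangle $|x-x_i|\le\eta/2$, $|y|\le H+\eta$ by a cyclic chain of squares of side $\eta/10$. Paint a white path along each maximal run of squares at distance at least $\eta$ from $\KK$.

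For $S\subset\{1,2\}$, let $Y_S$ be the result of the operations at $\ell_i$, $i\in S$. The number of possible patterns of runs is bounded in terms of $\eta$ and $H$. So there is an $A=A(\eta,H)$ such that, if an event has probability $q$ for $Y$, then the probability that it holds for some $Y_S$, with some choice of $\la$, is at most $Aq$.

The set $\KK$ is still black in $Y_S$. Let $\KK_S$ be the union of the black clusters of $Y_S$ that meet it. For $S\ne\emptyset$ this is a single cluster, containing the painted black crossings.

Consider a black path of $Y_S$ that avoids $\KK$ and starts in one of the black rectangles. After it last leaves their immediate neighbourhood, it is black in $Y$. It can cross the chain of squares only within $2\eta$ of $\KK$, and by (b) it cannot then travel a distance $1/20$. Hence $\KK_S\setminus\KK$ lies within distance $1/10$ of the lines $\ell_i$, $i\in S$. Moreover, its part near one line does not depend on the operation at the other.

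Take the set of points of $G$ that are clear of $\KK_S$. Discard those of its components that lie within distance $1/8$ of a line $\ell_i$ with $i\in S$, and call the remaining set $G_S$. Let $T_S$ be the total weight of the shut tame wedges of radius $\rho$ in $Y_S$ that border $\KK_S$ and have a seam that ends in $G_S$ and is clear of $\KK_S$ outside $B(z,3r)$, where $r=2$.

If $z$ is nearer to $\ell_1$ than to $\ell_2$, then within $B(z,2\rho)$ the data, $\KK_S$ and $G_S$ depend only on whether $1\in S$. The corresponding statement holds for the other points $z$. Therefore
\begin{equation}\label{incl}
 T_\emptyset=T_{\{1\}}+T_{\{2\}}-T_{\{1,2\}}.
\end{equation}
By Lemma~\ref{tame},
\[
 T_\emptyset=T^\rho(\la)+\eps_+X_++\eps_-X_-,
\]
where $\eps_+$ and $\eps_-$ indicate whether $C$ contains the upper and the lower end of the cylinder.

For $S\ne\emptyset$, the same lemma shows that $T_S$ is the sum of $T^\rho$ over the labels of $Y_S$ given by the components of $G_S$. Each of these labels has size at least $\eta_0$: its component either is all of $G$, or runs from distance about $1/10$ to distance $1/8$ from a line. Each is also planar, since its loop is confined by $K_+$, $K_-$ and the painted black crossings.

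\medskip\noindent\emph{The choice of $n$.}
The numbers $\eta_0$, $H$ and $A$ do not depend on $n$. By Lemma~\ref{closed}, we can choose a large $n$, in a bounded range, so that the sum of $c(m)$ over $\eta_0n/2\le m\le4Hn$ is as small as we please.

In the much larger cylinder, consider the sum of $|T^\rho|$ over the labels of size at least $\eta_0n$ whose loops lie in a given $n$ by $2Hn$ rectangle. By Cauchy--Schwarz and Lemma~\ref{err}, we can arrange that this sum exceeds $\eps n$ with probability at most $\eps/A$. So, with probability at least $1-C\eps$, all the planar labels of $Y$ under consideration have $|T^\rho|\le\eps n$, and $|T_S|\le\eps n$ for all $\la$ and all $S\ne\emptyset$. By \eqref{incl},
\[
 |T^\rho(\la)+\eps_+X_++\eps_-X_-|\le3\eps n.
\]
When $K$ is absent, this reads $|X_++X_-|\le3\eps n$. Since $X_+$ and $X_-$ are independent, there is a deterministic $X$ such that, with probability at least $1-C\eps$, both $X_+$ and $-X_-$ are within $C\eps n$ of $X$. Thus $T^\rho(\la)$ is within $C\eps n$ of $(\eps_--\eps_+)X$, which proves $(*)$.
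\end{proof}

\section{Cardy's formula}\label{sec_proof}

We first transfer Lemma~\ref{rank} from the cylinder to a polygon. Let $D$ be a polygon, where we now allow dyadic vertices. Let $f$ be a smooth real function with compact support in its interior. We use the board $ND$, with $N$ a large power of two and $\rho_*$ a small multiple of $N$. Regard $F$ as a function on $D$ by rescaling.

\begin{lemma}\label{eqn}
Let $\theta$, $n$ and $v$ be as in Lemma~\ref{rank}. If $N$ is large enough in terms of $n_1$ and $f$, then
\[
 \Big|N^{-2}\sum_{z\in N^{-1}\Z^2}F(z)\,v\cdot\nabla f(z)\Big|\le C_f\theta^c+o(1).
\]
\end{lemma}
\begin{proof}
On any board, put
\[
 k(z,u)=\E\sum_\la\big(v\cdot\Psi_z(\la)\big)\overline{\big(v\cdot\Psi_u(\la)\big)}.
\]
Write $k=k_0+k_1$, where $k_0$ comes from the labels with $\diam L\le n/10$. The kernel $k_0$ is bounded and translation invariant, has range less than $n/2$, and is the same for the polygon and the cylinder. On the cylinder, translation invariance gives
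\[
 \sum_uk_1(0,u)=\|v\cdot T\|^2\le\theta^2.
\]

We next compare $\sum_uk(z,u)$ on the two boards. For $|z-u|\le R$, the contributions agree unless a strand runs from $B(z,2R)$ to distance $n/100$. So these terms differ by $O((R/n)^c)$ each. By \eqref{kernel}, the terms with $|z-u|>R$ sum to $O(R^{-c})$. On the cylinder we also use the exponential decay of $k$ beyond distance $n$. Taking $R$ to be a small power of $n$, the two sums differ by $O(n^{-c})+o(1)$.

Hence $|\sum_uk_1(z,u)|\le C\theta^c+o(1)$ in the polygon. By \eqref{kernel} again, replacing $f(u/N)$ by $f(z/N)$ causes a negligible error when $N$ is large. Therefore
\[
 \E\sum_{\la\,:\,\diam L>n/10}\Big|\sum_zf(z/N)\,v\cdot\Psi_z(\la)\Big|^2
 \le C_f\theta^cN^2+o(1).
\]
Keep only the label $\la_*$, and apply Cauchy--Schwarz and Lemma~\ref{onept}. The errors in that lemma sum to $O(N^\kappa)+o(1)$. Summation by parts gives the result.
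\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take any sequence of meshes tending to $0$. Let $\theta\to0$, $N\to\infty$ and $a\to0$ along it, so slowly that Lemma~\ref{eqn} applies to more and more members of a countable list of polygons and test functions. To make the cells fit, we dilate by a factor tending to $1$, which will not matter. Passing to a subsequence, we may assume that $v$ converges. Its limit is a unit vector, still denoted by $v$, which does not depend on the polygon.

Fix a polygon $D$. Moving the end of the cut from $z$ to a nearby point changes $J$ only if all three strands from $\infty$ come near $z$. So the functions $F$ are asymptotically equicontinuous on $D$, by Lemma~\ref{five} in the interior and the one-arm bound near the boundary. Every subsequential limit, still denoted by $F$, is continuous. By Lemma~\ref{eqn} it satisfies
\begin{equation}\label{CR}
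 v_1\partial_xF+v_2\partial_yF=0
\end{equation}
in the sense of distributions.

Let $z$ lie on the boundary arc $u_0u_1$. Then the four boundary arcs are alternately black and white, and the strand from $z$ ends at $u_0$ or $u_1$. It ends at $u_1$ precisely when the arcs $u_0z$ and $u_1u_2$ are joined by a path of their colour. Thus, before passing to the limit,
\begin{equation}\label{bdry}
 F(z)=1+(\omega-1)\,\Pr(\text{these arcs are joined}).
\end{equation}
The other two arcs are similar. So the limit $F$ maps the three arcs of $\partial D$ into the three sides of $\Delta$, and winds once around $\partial\Delta$.

If $v_1$ and $v_2$ were linearly dependent over $\RR$, then by \eqref{CR} $F$ would be constant along parallel segments. It would then map all of $D$ into $\partial\Delta$, which is impossible for a map winding once on the boundary. So there is an invertible real-linear map $\Lambda$, depending only on $v$, such that $F\circ\Lambda^{-1}$ is holomorphic. By the argument principle, $\Lambda$ preserves orientation, and $F\circ\Lambda^{-1}$ maps $\Lambda D$ conformally onto $\Delta$. By \eqref{bdry}, the probability in the block model of crossing a polygonal quad $Q$ converges to $\Phi(\Lambda Q)$.

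Now let $Q$ be any quad. By the Schoenflies Theorem, we can approximate it by two polygonal quads $Q^-$ and $Q^+$ with the following properties. Any curve close enough to a crossing of $Q^-$ contains a crossing of $Q$, and any curve close enough to a crossing of $Q$ contains a crossing of $Q^+$. The function $\Phi$ is continuous under uniform convergence of marked boundaries, by Rad\'o's Theorem~\cite[Theorem~2.11]{Pomm}. Hence, by Lemma~\ref{couple}, in the original model
\[
 \Pr(H_\delta(Q))\to\Phi(\Lambda Q)
\]
along our subsequence, for every quad $Q$.

By (ii), the limit is unchanged if $Q$ is rotated through a right angle. So the linear map $\Lambda i\Lambda^{-1}$ preserves the modulus of every quad. Testing it on a rectangle aligned with its principal axes shows that it is a similarity. It has order four, so it is multiplication by $\pm i$. As $\Lambda$ preserves orientation, $\Lambda$ is complex-linear, and $\Phi(\Lambda Q)=\Phi(Q)$. Every sequence of meshes thus has a subsequence along which Cardy's formula holds, and the theorem follows.
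\end{proof}

It is essential for this argument that duality is realized by a translation, which becomes invisible in the limit. We obtain nothing for site percolation on $\Z^2$, or for those self-dual models in~\cite{BRpoly} whose only dualities involve a rotation or a reflection.

\end{document}
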